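\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\oD}{\overline{\Delta}}

\title{On the Oka property of complements of anticanonical divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the complement of a smooth irreducible anticanonical divisor in a rationally connected projective manifold is an Oka manifold. In particular, all Tian--Yau spaces are Oka. The result extends to normal crossing pairs $(X,D)$ with $-(K_X+D)$ nef, provided that $D$ is irreducible or has big components. As an application, the complement of a simple normal crossing hypersurface of degree $d$ in $\PP^n$ is Oka if and only if $d\leq n+1$. We first reduce the Oka property to a contraction property near a general point. We then construct copies of $\CC^*$ with one end at a general point of the boundary, and use them to push the boundary points of a rational curve out of any given disc.
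\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The study of holomorphic maps omitting a divisor begins with Picard's theorem. The complement of at most two points in $\PP^1$ receives many entire maps, while the complement of three points receives only constant ones. Carlson and Griffiths \cite{CG72} extended the second statement to higher dimensions: if $D$ is an ample simple normal crossing divisor on a projective manifold $X$ of dimension $n$ and $K_X+D$ is ample, then every holomorphic map $\CC^n\to X\setminus D$ has identically vanishing Jacobian.

The natural extension of the first statement belongs to Oka theory. A complex manifold $Y$ is \emph{Oka} if, for every $m$, every holomorphic map to $Y$ from a neighbourhood of a compact convex set $K\subset\CC^m$ is a uniform limit on $K$ of entire maps $\CC^m\to Y$. Building on work of Gromov \cite{Gro89}, Forstneri\v{c} \cite{For06} showed that this condition implies the Oka principle for maps from Stein manifolds to $Y$. One is thus led to ask which complements of divisors are Oka.

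For hypersurfaces in $\PP^n$, this question is discussed in \cite{FL11,Han14} and \cite[Chapter~7]{For17}. The complement of a smooth quadric is homogeneous, hence Oka. Hanysz \cite{Han14} determined which complements of hyperplane arrangements are Oka. Buzzard and Lu \cite{BL00} proved that the complement of a smooth plane cubic is dominable by $\CC^2$. In the compact Calabi--Yau setting, all K3 surfaces have recently been shown to be Oka \cite{OAI26}.

We consider the following expected counterpart of the Carlson--Griffiths theorem.

\begin{conjecture}\label{conj:pairs}
Let $X$ be a rationally connected projective manifold and let $D\neq0$ be a simple normal crossing divisor such that $-(K_X+D)$ is nef. Then $X\setminus D$ is Oka.
\end{conjecture}

Its most classical case is the following.

\begin{conjecture}\label{conj:hypersurface}
The complement of a smooth hypersurface of degree at most $n+1$ in $\PP^n$ is Oka.
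\end{conjecture}

We prove Conjecture~\ref{conj:pairs} for every irreducible boundary, in all dimensions and for all Picard numbers, and also for a large class of reducible boundaries.

\begin{theorem}[=Theorem~\ref{thm:main}]
Let $X$ be a rationally connected projective manifold and let $D\neq 0$ be a simple normal crossing divisor such that $-(K_X+D)$ is nef. Assume that $D$ is irreducible, or that every component of $D$ is big. Then $X\setminus D$ is Oka.
\end{theorem}

We do not treat reducible boundaries having a component which is not big.

The theorem has several applications. The complement of a smooth anticanonical divisor in any Fano manifold is Oka, and is the image of a holomorphic map from $\CC^n$ (=Corollary~\ref{cor:tian-yau}). These complements are the Tian--Yau spaces, which carry the complete Ricci-flat metrics of \cite{TY90}. If $X$ has Picard number one, then $X\setminus D$ is Oka if and only if $-(K_X+D)$ is nef (=Corollary~\ref{cor:rank-one}), which settles Conjecture~\ref{conj:hypersurface}. We obtain a similar classification for affine hypersurfaces (=Corollary~\ref{cor:affine}).

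\subsection{Methodology}
The proof has three steps. We first show that $Y$ is Oka as soon as a small neighbourhood of a general point can be contracted to a point along arbitrarily large holomorphic discs. This is a local variant of Kusakabe's characterization of Oka manifolds by entire curves in mapping spaces \cite{Kus17}. The proof combines his idea of inserting a Runge polynomial into such a curve with the extension across sectors used by Alarc\'on and Forstneri\v{c} \cite{AF23}. We claim no priority for local criteria of this kind, and give a full proof of the version that we need.

Next we construct, for each component $D_i$ of $D$, a covering family of rational curves which meet $D$ in at most two points, one of them a transversal intersection with $D_i$ at a general point. We take a proper family of rational curves through a fixed point and force all but one of their boundary points to collide. Such collision arguments are familiar from logarithmic bend-and-break \cite{KM99,LZ17}. The resulting curve need not move, and we make it move by the comb construction of Koll\'ar--Miyaoka--Mori \cite{KMM92}.

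Finally, we take a very free rational curve in $X$ and join each of its boundary points to infinity by a slit. Along a slit, the curve lifts to one of the above families, where $D$ is given by the vanishing of the fibre coordinate $w$. We replace $w$ by the exponential of a polynomial which approximates $\log w$ on the banks of the slit. After gluing, we obtain arbitrarily large discs in $X\setminus D$, to which the criterion applies.

\subsection{Notations and terminology}
We work over $\CC$, and manifolds are connected. We write $\Delta_r=\{\tau\in\CC:|\tau|<r\}$. The radii of a closed polydisc are allowed to vanish. For a compact set $K\subset\CC^m$, we write $\cO(K,Y)$ for the set of maps to $Y$ which are holomorphic near $K$. Approximation refers to a fixed complete Riemannian distance on $Y$.

A morphism $g:\PP^1\to X$ is \emph{free} if $g^*T_X$ is globally generated, and \emph{very free} if $g^*T_X$ is ample. We write $E\cdot g=\deg g^*\cO(E)$ for a divisor $E$. On a rationally connected projective manifold, any two points lie on a rational curve, and very free curves exist \cite[IV.3.9]{Kol96}.

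\section{A local criterion for the Oka property}
In this section, $Y$ is a complex manifold. After two lemmas on gluing and extension, we reduce the Oka property of $Y$ to a condition near a general point.

\subsection{Preliminary results}
A \emph{spray} with \emph{core} $f:N\to Y$ is a holomorphic map $F:N\times B\to Y$, where $B$ is an open polydisc about $0\in\CC^k$, such that $F(z,0)=f(z)$ and $\partial_bF(z,0):\CC^k\to T_{f(z)}Y$ is surjective for every $z$. We can always increase $k$ by adding variables on which $F$ does not depend. Besides the theorems of Runge and Mergelyan, we use the following standard facts.
\begin{enumerate}
\item If $K$ is compact and convex, every $f\in\cO(K,Y)$ is the core of a spray near $K$ \cite[\S5.10]{For17}.
\item Surjections of holomorphic vector bundles on a Stein manifold split, and holomorphic vector bundles on a convex domain are trivial (Cartan, Grauert).
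\item On a smoothly bounded strongly convex domain, the equation $\bar\partial u=\alpha$, for smooth bounded $\bar\partial$-closed $(0,1)$-forms $\alpha$, has a linear solution operator which is bounded in the supremum norm \cite[Chapter~2]{HL84}.
\end{enumerate}

\begin{definition}\label{def:null}
Let $f_0,f_1:N\to Y$ be holomorphic. A \emph{link} from $f_0$ to $f_1$ consists of an open polydisc $B$, a neighbourhood $W$ of $\{0,1\}\subset\CC$, and holomorphic maps
$$H^\nu:N\times B\times\Delta_\nu\to Y,\qquad \nu=2,3,\ldots,$$
which converge locally uniformly on $N\times B\times W$ to a map $H$ such that $H(\cdot,\cdot,i)$ is a spray with core $f_i$ for $i=0,1$.

A map is \emph{null} if a finite chain of links joins it to a constant map. It is \emph{null near} a compact set $K$ if its restriction to some open neighbourhood of $K$ is null.
\end{definition}

Note that $N$ and $B$ do not depend on $\nu$. If $f$ is null, then so is $f\circ p$ for every holomorphic map $p$.

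A \emph{crosscut} of $\oD_R$ is a piecewise smooth Jordan arc in $\oD_R$ meeting $\partial\Delta_R$ exactly in its two endpoints. Finitely many disjoint crosscuts divide $\oD_R$ into closed regions $Q_i$. Two regions are disjoint or meet along one crosscut, and no three regions meet. We need the following form of the gluing of sprays (compare \cite[\S5.9]{For17}).

\begin{lemma}\label{lem:gluing}
Let $L\subset\CC^m$ be compact and convex, and let $\lambda$ be a linear form with $\lambda(L)\subset\Delta_R$. Let $Q_i$ be as above and put $L_i=L\cap\lambda^{-1}(Q_i)$. Let $\Phi_i^\nu:W_i\times B\to Y$ be holomorphic maps, where $W_i$ is a fixed neighbourhood of $L_i$. Assume that for $i\neq j$ there is a neighbourhood $W_{ij}$ of $L_i\cap L_j$ such that $\Phi_i^\nu$ and $\Phi_j^\nu$ converge locally uniformly on $W_{ij}\times B$ to two sprays with the same core.

Then for large $\nu$ there are $f^\nu\in\cO(L,Y)$ and $\beta_i^\nu\in\cO(L_i,B)$ such that $f^\nu(z)=\Phi_i^\nu(z,\beta_i^\nu(z))$ on $L_i$, and $\beta_i^\nu\to0$ uniformly on $L_i$.
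\end{lemma}

\begin{proof}
Choose a convex neighbourhood $\Omega$ of $L$ with $\lambda(\Omega)\Subset\Delta_R$ and open neighbourhoods $V_i$ of $Q_i$. Put $\Omega_i=\Omega\cap\lambda^{-1}(V_i)$ and $\Omega_{ij}=\Omega_i\cap\Omega_j$. These sets are pseudoconvex. If the neighbourhoods are small, then $\Omega_i\Subset W_i$, $\Omega_{ij}\Subset W_{ij}$, and triple intersections are empty.

We first make the derivatives of the two limit sprays agree. Fix $i<j$, let $F,F'$ be the limits of $\Phi_i^\nu,\Phi_j^\nu$ over $\Omega_{ij}$, and let $g$ be their core. Let $A,A':\cO^k\to g^*T_Y$ be their derivatives in $b$ at $0$. Choose holomorphic matrices $S,S'$ with $A'S=A$ and $AS'=A'$. Then
$$T_{ij}(u,v)=\bigl(v+S(u-S'v),\;u-S'v\bigr)$$
is an automorphism of $\cO^{2k}$ satisfying $(A'\oplus0)T_{ij}=A\oplus0$. The $T_{ij}$ define a vector bundle on $\Omega$, which is trivial. Hence there are invertible holomorphic matrices $M_i$ on $\Omega_i$ with $M_j=T_{ij}M_i$. We add $k$ dummy variables, replace $\Phi_i^\nu(z,b)$ by $\Phi_i^\nu(z,M_i(z)b)$, and shrink $\Omega$, $V_i$ and $B$. Thus we may assume that $A=A'$ on every overlap.

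Let $\sigma$ be a holomorphic right inverse of $A$. The map $(z,\xi)\mapsto(z,F(z,\xi))$ identifies a neighbourhood of the zero section of the bundle $\operatorname{im}\sigma$ with a neighbourhood of the graph of $g$. Write its inverse as $(z,y)\mapsto(z,\psi(z,y))$. Shrink once more, so that $\Omega$ is smoothly bounded and strongly convex and all these data are defined near $\overline{\Omega}_{ij}$. For small $b,b'$ and large $\nu$, put
$$E_{ij}^\nu(z,b,b')=\psi\bigl(z,\Phi_i^\nu(z,b)\bigr)-\psi\bigl(z,\Phi_j^\nu(z,b')\bigr)-\sigma A(b-b').$$
These maps converge uniformly to a map which vanishes to second order at $b=b'=0$. If
\begin{equation}\label{eq:match}
b-b'+E_{ij}^\nu(z,b,b')=0,
\end{equation}
then applying the projection $\sigma A$ shows that the two values of $\psi$ agree. Hence $\Phi_i^\nu(z,b)=\Phi_j^\nu(z,b')$.

Let $\mathcal B$ be the Banach space of families $c=(c_{ij})_{i<j}$ of bounded holomorphic vector-valued functions on the $\Omega_{ij}$, and put $c_{ji}=-c_{ij}$. Take a smooth partition of unity $(\chi_j)$ on $\oD_R$ subordinate to $(V_j)$. The functions $u_i=\sum_{j\neq i}(\chi_j\circ\lambda)c_{ij}$ on $\Omega_i$ satisfy $u_i-u_j=c_{ij}$, so the forms $\bar\partial u_i$ patch to a bounded form on $\Omega$. Subtracting the solution given by (3), we obtain bounded holomorphic functions $\beta_i(c)$ on $\Omega_i$, depending linearly and continuously on $c$, with $\beta_i(c)-\beta_j(c)=c_{ij}$.

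By the Cauchy estimates, for large $\nu$ the map
$$c\longmapsto\Bigl(-E_{ij}^\nu\bigl(\cdot,\beta_i(c),\beta_j(c)\bigr)\Bigr)_{i<j}$$
has Lipschitz constant at most $1/2$ on a fixed small ball in $\mathcal B$, and its value at $0$ tends to $0$. It therefore has a fixed point $c^\nu\to0$. The functions $\beta_i^\nu=\beta_i(c^\nu)$ satisfy \eqref{eq:match}, so the maps $\Phi_i^\nu(z,\beta_i^\nu(z))$ patch on $\Omega$.
\end{proof}

We next extend a map across a circle, assuming that it is null near each slice over the circle.

\begin{lemma}\label{lem:extension}
Let $L\subset\CC^m$ be a compact convex set containing $0$, let $\lambda$ be a linear form, and let $Q\subset\CC$ be a closed disc with $0$ in its interior. Put $K=L\cap\lambda^{-1}(Q)$. Assume that $f\in\cO(K,Y)$ is null near $L\cap\lambda^{-1}(a)$ for every $a\in\partial Q$. Then $f$ is a uniform limit on $K$ of maps in $\cO(L,Y)$.
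\end{lemma}

\begin{proof}
Let $F$ be a spray with core $f$ on a neighbourhood $N$ of $K$. By compactness, we can divide $\partial Q$ into short arcs $I_j$, with endpoints $a_j,a_{j+1}$, such that $f$ is null on an open set $N_j\subset N$ containing $L\cap\lambda^{-1}(I_j)$. Choose $R$ with $Q\cup\lambda(L)\subset\Delta_R$, and put
$$\ell_j=\{sa_j:s\geq1\}\cap\oD_R,\qquad \Gamma_j=\ell_j\cup I_j\cup\ell_{j+1}.$$
Define a continuous function $\theta$ on $Q\cup\bigcup_j\ell_j$ by $\theta=1$ on $Q$ and $\theta(sa_j)=1/s$. If $z\in L$ and $\lambda(z)\in\Gamma_j$, then $\theta(\lambda(z))z\in L\cap\lambda^{-1}(I_j)$, because $L$ is convex and contains $0$. By Mergelyan's theorem, we can approximate $\theta$ by a polynomial $\widetilde\theta$. The polynomial map $p(z)=\widetilde\theta(\lambda(z))z$ is then as close to the identity on $K$ as we wish, and it satisfies
$$p(K)\subset N,\qquad p\bigl(L\cap\lambda^{-1}(O_j)\bigr)\subset N_j$$
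for some neighbourhood $O_j$ of $\Gamma_j$. We fix $p$. It suffices to approximate $f\circ p$ on $K$.

Let $f|_{N_j}=f_{j,0},\ldots,f_{j,r_j}=y_j$ be a chain ending in a constant, and let $(H_{j,i}^\nu)$ be the link from $f_{j,i-1}$ to $f_{j,i}$. Pushing $\Gamma_j$ slightly into the sector beyond it, we obtain disjoint nested crosscuts $e_{j,0},\ldots,e_{j,r_j}$, with the region between $\Gamma_j$ and $e_{j,r_j}$ contained in $O_j$. All these crosscuts together divide $\oD_R$ into regions of three kinds, and we assign maps to them as follows.
\begin{itemize}
\item On the central region, which contains $Q$, we take $F(p(z),b)$.
\item On the band between $e_{j,i-1}$ and $e_{j,i}$, we take $H_{j,i}^{\mu(\nu)}\bigl(p(z),b,\chi^\nu(\lambda(z))\bigr)$. Here the $\chi^\nu$ are polynomials, given by Runge's theorem, which tend to $0$ on a fixed neighbourhood of $e_{j,i-1}$ and to $1$ on a fixed neighbourhood of $e_{j,i}$. The index $\mu(\nu)\geq\nu$ is chosen so that $|\chi^\nu|<\mu(\nu)$ on $\oD_R$.
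\item On the region beyond $e_{j,r_j}$, we take a spray with constant core $y_j$.
\end{itemize}
Near $L\cap\lambda^{-1}(e_{j,i})$, the maps on both sides converge to sprays with core $f_{j,i}\circ p$. Lemma~\ref{lem:gluing} gives maps in $\cO(L,Y)$ which converge to $f\circ p$ uniformly on $K$.
\end{proof}

\subsection{From local contractions to the Oka property}
Lemma~\ref{lem:extension} turns null maps on slices into approximation on larger sets. Conversely, an approximation on a large set gives a link, by contracting the source. We alternate between these two steps.

\begin{theorem}\label{thm:criterion}
Let $Z\subsetneq Y$ be a closed analytic subset. Assume that every point of $Y\setminus Z$ has an open neighbourhood $V$ such that the inclusion $V\to Y$ is null. Then $Y$ is Oka.
\end{theorem}

\begin{proof}
\emph{Step 1: contracting one variable.} Let $P$ be a closed polydisc centred at $0$, and let $F$ be a spray with core $f$ near $P\times\oD_r$. Assume that $F$ is null near $P\times\{a\}\times\{0\}$ for all $a\in\partial\Delta_r$ and for one point $a=a_0\in\Delta_r$. We claim that $f$ is null near $P\times\oD_{r'}$ for every $r'<r$.

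By compactness, there are closed polydisc neighbourhoods $P^+$ of $P$ and $B^+$ of $0$ such that $F$ is defined near $P^+\times\oD_r\times B^+$ and is null near $P^+\times\{a\}\times B^+$ for all these $a$. By Lemma~\ref{lem:extension}, there are maps $G^\nu\in\cO(P^+\times\oD_{r+2r\nu}\times B^+,Y)$ converging to $F$ uniformly on $P^+\times\oD_r\times B^+$. Choose $r'<r''<r$. Then
$$H^\nu(z,w,b,\tau)=G^\nu\bigl(z,\,w+\tau(a_0-w),\,b\bigr)$$
is a link from $f(z,w)$ to $f(z,a_0)$ on $\operatorname{int}P^+\times\Delta_{r''}$. The latter map is null, which proves the claim.

\emph{Step 2: polydiscs.} We show that every $f\in\cO(P,Y)$ is null near $P$, for every closed polydisc $P$ in any $\CC^m$. We use induction on the number of positive radii.

Suppose first that $P=\{0\}$. If $f(0)\notin Z$, the assertion follows from the hypothesis. Otherwise, take a spray $F_0$ with core $f$. As $F_0(0,\cdot)$ is a submersion at $0$, there are a vector $v$ and $r>0$ such that $\widetilde f(z,w)=F_0(z,wv)$ satisfies $\widetilde f(0,w)\notin Z$ for $0<|w|\leq r$. By the case just treated, Step 1 applies to $\widetilde f$. Restricting to $w=0$, we see that $f$ is null near $0$.

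In general, write $P=P_1\times\oD_{r'}$ with $r'>0$, and take $r$ slightly larger than $r'$. The polydiscs $P_1\times\{a\}\times\{0\}$ have fewer positive radii than $P$, so Step 1 applies by induction.

\emph{Step 3: convex sets.} We prove the following statements by induction on $m$. Here $K\subset L\subset\CC^m$ are compact convex sets, $P$ is a closed polydisc of any dimension, and $f\in\cO(K\times P,Y)$.
\begin{enumerate}
\item[(a)] The map $f$ is a uniform limit on $K\times P$ of maps in $\cO(L\times P,Y)$.
\item[(b)] The map $f$ is null near $K\times P$.
\end{enumerate}
For $m=0$, (a) is trivial and (b) is Step 2. Let $m>0$. We may assume that $0\in K\times P$.

For (a), choose an open set $N\supset K$ such that $f$ is defined near $N\times P$. For each $z\in L\setminus N$, there are a linear form $\lambda$ and a closed disc $Q$ with $\lambda(K)\subset\operatorname{int}Q$ and $\lambda(z)\notin Q$. By compactness, finitely many such pairs give
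$$K\subset L\cap\lambda_1^{-1}(Q_1)\cap\dots\cap\lambda_s^{-1}(Q_s)\subset N.$$
We remove these $s$ conditions one at a time by Lemma~\ref{lem:extension}. In suitable affine coordinates, each slice occurring in that lemma has the form $K'\times(\{0\}\times P)$ with $K'\subset\CC^{m-1}$ compact and convex. Hence its hypothesis follows from (b) for $m-1$.

For (b), take a spray $F$ with core $f$, defined near $K^+\times P^+\times B^+$, where $K^+$ is a compact convex neighbourhood of $K$ and $P^+,B^+$ are closed polydisc neighbourhoods of $P$ and $0$. By (a), $F$ is a uniform limit on this set of maps $G^\nu$ defined for $z$ in arbitrarily large balls. On a fixed smaller neighbourhood of $K\times P$, the maps $G^\nu((1-\tau)z,w,b)$ form a link from $f(z,w)$ to $f(0,w)$. The latter map is null near $K\times P$ by Step 2.

Finally, take $P$ to be a point and apply (a) repeatedly to an exhaustion of $\CC^m$ by balls, with summable errors. The limit is an entire map approximating $f$ on $K$.
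\end{proof}

\section{Rational curves with two points on the boundary}
In this section, $X$ is a projective manifold of dimension $n$, $D=D_1+\dots+D_r$ is a nonzero simple normal crossing divisor, and $Y=X\setminus D$. Under the hypotheses of the main theorem, we construct families of maps $\CC^*\to Y$ with one end sweeping out a given component $D_i$.

\subsection{Log free curves and combs}
Let $g:\PP^1\to X$ be a morphism whose image is not contained in $D$. There is an exact sequence
$$0\to g^*T_X(-\log D)\to g^*T_X\to\bigoplus_j\cO_{g^*D_j}(g^*D_j)\to0.$$
On global sections, the second map is the differential at $g$ of the map
$$\Theta:g\longmapsto(g^*D_1,\ldots,g^*D_r)\in\prod_j|\cO_{\PP^1}(D_j\cdot g)|.$$
Thus the fibre of $\Theta$ has tangent space $H^0(g^*T_X(-\log D))$. We call $g$ \emph{log free} if $g^*T_X(-\log D)$ is globally generated. This is an open condition. It implies that $\Mor(\PP^1,X)$ is smooth at $g$ and that $\Theta$ is a submersion at $g$.

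\begin{lemma}\label{lem:very-general}
There is a countable union $\cN\supset D$ of proper closed subsets of $X$ such that every nonconstant $g:\PP^1\to X$ with $g(\PP^1)\not\subset\cN$ has the following properties.
\begin{enumerate}
\item If $g^{-1}(D)\subset\{0,\infty\}$, then $g$ is log free.
\item If $D_j$ is big, then $D_j\cdot g>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
There are countably many tuples of divisors supported on $\{0,\infty\}$. In the fibre of $\Theta$ over such a tuple, the maps which are not log free form a closed subset with countably many irreducible components $T$. Each $T$ is invariant under the action of $\CC^*$ on the source.

Suppose that the curves of $T$ sweep out a dense subset of $X$. Then evaluation at $1$ is dominant on $T$. By generic smoothness, for general $g\in T$ the bundle $g^*T_X(-\log D)$ is generated by its sections at the point $1$. Being a sum of line bundles, it is then globally generated, a contradiction. Hence each $T$ sweeps out a subset whose closure is proper, and we include these closures in $\cN$.

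If $D_j$ is big, then a multiple of $D_j$ is linearly equivalent to the sum of an ample divisor and an effective divisor. We also include the support of the latter in $\cN$.
\end{proof}

We fix $\cN$ from now on.

\begin{definition}
A point of $Y$ is \emph{good} if it lies outside $\cN$, or lies on a complete rational curve which is contained in $Y$ and not contained in $\cN$.
\end{definition}

The next lemma is the comb argument of \cite{KMM92} (see \cite[II.7.9]{Kol96}), with jets fixed along the boundary.

\begin{lemma}\label{lem:comb}
Let $g:\PP^1\to X$ be a nonconstant morphism whose image contains a good point, and let $\tau_0\in\PP^1$. Then there is $g':\PP^1\to X$ such that
$$g'(\PP^1)\not\subset\cN,\qquad g'(\tau_0)=g(\tau_0),\qquad g'^*D_j=g^*D_j\quad\text{for all }j.$$
In particular, if a complete rational curve in $Y$ contains a good point, then all its points are good.
\end{lemma}

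\begin{proof}
We may assume that $g(\PP^1)\subset\cN$. Then $g$ meets a rational curve in $Y$ which is not contained in $\cN$, and this curve is free by Lemma~\ref{lem:very-general}. Let $\Sigma\subset\PP^1$ be the subscheme defined by the divisor $2g^*D+[\tau_0]$.

Consider the pairs $(c,q)$, where $c:\PP^1\to Y$ is free and $c(0)=g(q)$. They form a scheme which is smooth over the $q$-line. The component containing our given curve therefore dominates the $q$-line, and its very general member is not contained in $\cN$. Hence, for every $m$, we can find such pairs $(c_1,q_1),\ldots,(c_m,q_m)$ with distinct $q_i\in\CC\setminus\Sigma$ and $c_i(\PP^1)\not\subset\cN$.

Let $\mathcal C$ be the blow-up of $\PP^1\times\CC^m$ along the disjoint subvarieties $\{q_i\}\times\{s_i=0\}$. Its fibre over $s\in\CC^m$ is $\PP^1$ with a tooth attached at $q_i$ whenever $s_i=0$. The maps $g$ and $c_i$ define a morphism $f:\mathcal C_0\to X$. Let $\mathcal M\to\CC^m$ be the scheme of morphisms from the fibres of $\mathcal C$ to $X$ which agree with $g$ on $\Sigma$. By \cite[II.1.7]{Kol96},
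$$\dim_f\mathcal M\geq\chi\bigl(f^*T_X(-\Sigma)\bigr)+m=-K_X\cdot g-\sum_iK_X\cdot c_i+n(1-\deg\Sigma)+m.$$
On the other hand, the deformations of the free map $c_i$ with fixed value at $0$ have dimension $-K_X\cdot c_i$. Hence the fibre of $\mathcal M$ over $0$ satisfies
$$\dim_f\mathcal M_0\leq\dim_g\Mor(\PP^1,X)-\sum_iK_X\cdot c_i.$$
For large $m$, there is therefore an irreducible curve in $\mathcal M$ through $f$ on which some $s_i$ does not vanish identically.

Let $g'$ be the restriction to the main component $\PP^1$ of a very general member of this curve. The images of these restrictions specialize to a curve containing $c_i(\PP^1)$, so $g'(\PP^1)\not\subset\cN$. The remaining teeth are deformations of curves in $Y$, so $D_j\cdot g'=D_j\cdot g$. Since $g'$ and $g$ agree on $\Sigma$, we have $g'^*D_j\geq g^*D_j$, and equality follows.
\end{proof}

\subsection{Constructing a transversal end}
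We now choose a rational curve of minimal degree among those joining a good point to the boundary. Lemma~\ref{lem:comb} ensures that it cannot break, and the nefness of $-(K_X+D)$ gives enough deformations to make its boundary points collide.

\begin{proposition}\label{prop:two-ends}
Assume that $X$ is rationally connected, that $-(K_X+D)$ is nef, and that $D$ is irreducible or has only big components. Then for every $i$ there is a log free morphism $g_i:\PP^1\to X$ such that $g_i^{-1}(D)\subset\{0,\infty\}$, $g_i(0)\in D_i$, and $g_i^*D$ has multiplicity one at $0$.
\end{proposition}

\begin{proof}
Since $X$ is rationally connected, there is a morphism $g:\PP^1\to X$ whose image meets $D$ and contains a good point $x$. Among all such pairs $(g,x)$, choose one for which $g$ has minimal degree with respect to a fixed ample class. Put $e_j=D_j\cdot g$ and $e=\sum_je_j$. Every $e_j$ is positive. This is clear if $D$ is irreducible, and otherwise follows from Lemmas~\ref{lem:comb} and~\ref{lem:very-general}(2).

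Let $H$ be the projective moduli space of one-pointed stable maps of genus zero and class $g_*[\PP^1]$ which send the marked point to $x$ \cite{FP97}. We claim that every such map has source $\PP^1$ and is birational onto its image. Its image meets $D$, since $e>0$. Take a shortest chain of components from the marked point to a component $C$ whose image meets $D$. The earlier components map into $Y$. Applying Lemma~\ref{lem:comb} along the chain, we see that the image of $C$ contains a good point. By minimality, $C$ carries the whole degree and maps birationally onto its image. All other components are contracted, and with only one marked point, stability excludes them. This proves the claim.

Thus the maps in $H$ have no automorphisms, and $H$ carries a universal $\PP^1$-bundle $\mathcal U$ with a section $\sigma$ which is contracted to $x$. Deformation theory and nefness give
$$\dim H\geq-K_X\cdot g-2\geq e-2.$$
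We replace $H$ by a reduced irreducible component of maximal dimension.

Since $x\notin D$, the pullback of $D_j$ to $\mathcal U$ is a relative divisor of degree $e_j$ in the affine line bundle $\mathcal U\setminus\sigma$. The barycentre of the pullback of $D$ is a section, which makes $\mathcal U\setminus\sigma$ the total space of a line bundle $A$. The normal bundle of $\sigma$ is $A^{-1}$. Only finitely many points of $H$ give the same image curve in $X$. Hence the ruled surface over the normalization of any curve in $H$ maps onto a surface in $X$, and its contracted section has negative self-intersection. It follows that $A$ has positive degree on every curve in $H$.

In the fibre coordinate $u$ of $A$, the pullback of $D_j$ is given by a monic polynomial
$$P_j(u)=u^{e_j}+c_{j,1}u^{e_j-1}+\dots+c_{j,e_j},\qquad c_{j,k}\in H^0(H,A^k),\qquad\sum_jc_{j,1}=0.$$
We distinguish two cases.

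Suppose first that the $c_{j,k}$ have no common zero. Then $e\geq2$, and they define a morphism from $H$ to a weighted projective space of dimension $e-2$. An ample line bundle pulls back to a positive power of $A$, so this morphism contracts no curve. It is therefore finite, and it is surjective since $\dim H\geq e-2$. In particular, after scaling $u$, some member of $H$ has
$$P_i=(u+e-1)(u-1)^{e_i-1},\qquad P_j=(u-1)^{e_j}\quad(j\neq i).$$
Reparametrize this curve so that $u=1-e$ and $u=1$ become $0$ and $\infty$. It passes through the good point $x$. By Lemma~\ref{lem:comb}, there is a curve with the same boundary divisors which is not contained in $\cN$. It is log free by Lemma~\ref{lem:very-general}, and we take it as $g_i$.

Suppose now that the $c_{j,k}$ have a common zero. The corresponding curve passes through $x$ and meets $D$ at a single point of $\PP^1$, which we place at $\infty$. As before, we obtain a log free curve with the same boundary divisors. Since $\Theta$ is a submersion there, it has a log free deformation whose boundary divisors are $[a]+(e_i-1)[\infty]$ for $D_i$ and $e_j[\infty]$ for $j\neq i$, with $a\neq\infty$. Translating $a$ to $0$ gives $g_i$.
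\end{proof}

\begin{corollary}\label{cor:families}
Under the hypotheses of Proposition~\ref{prop:two-ends}, for every $i$ there are a smooth variety $T_i$ of dimension $n-1$ and a morphism $G_i:T_i\times\CC\to X$ such that
$$G_i^{-1}(D)=T_i\times\{0\},\qquad G_i(T_i\times\{0\})\subset D_i,$$
and $G_i$ is \'etale along $T_i\times\{0\}$.
\end{corollary}

\begin{proof}
The fibre of $\Theta$ through $g_i$ is smooth at $g_i$. The point $g_i(0)$ lies on no other component of $D$, and $g_i^*T_X(-\log D)$ is globally generated. Hence evaluation at $0$ maps this fibre submersively to $D_i$ near $g_i$. Choose a smooth locally closed subvariety $T_i$ of the fibre which is \'etale over $D_i$, and let $G_i$ be the evaluation map. It is \'etale along $T_i\times\{0\}$ because the curves are transversal to $D_i$ at $0$.
\end{proof}

\section{Conjecture~\ref{conj:pairs} for irreducible boundaries and big components}
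In this section, we use the families $G_i$ to convert rational curves in $X$ into large discs in $Y=X\setminus D$. We then apply Theorem~\ref{thm:criterion}.

\subsection{Pushing the boundary points to infinity}
Definition~\ref{def:null} requires the parameter space of our discs to be independent of their radius. This will follow from the compactness of the slits in $\PP^1$.

\begin{proposition}\label{prop:pushing}
Assume that $X$ is rationally connected and that morphisms $G_i$ as in Corollary~\ref{cor:families} exist for all $i$. Then every point in a nonempty Zariski open subset of $Y$ has an open neighbourhood $V$ such that the inclusion $V\to Y$ is null.
\end{proposition}

\begin{proof}
Each $G_i$ is dominant and generically finite. Let $X^\circ\subset Y$ be a nonempty Zariski open subset over which all the $G_i$ are finite \'etale coverings. Put $D^\circ=\bigcup_iG_i(T_i\times\{0\})$. Then $D\setminus D^\circ$ is closed of codimension at least two in $X$.

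Let $M$ be an irreducible component of the space of very free morphisms $\PP^1\to X$. It is smooth, and evaluation at any two distinct points of $\PP^1$ is a submersion $M\to X\times X$. A general free curve avoids a given closed subset of codimension at least two \cite[II.3.7]{Kol96}. Hence the maps $\varphi$ with
$$\varphi(\PP^1)\cap D\subset D^\circ,\qquad\varphi(0),\varphi(1),\varphi(\infty)\in X^\circ$$
form a nonempty open subset of $M$, and their values at $0$ form a Zariski open subset of $Y$. Let $y=\varphi_0(0)$ be such a value, and put $y_1=\varphi_0(1)$. Choose holomorphic coordinates $m$ on $M$ centred at $\varphi_0$, and write $\varphi(m,\tau)$ for the universal map.

\emph{Lifting along the slits.} Only finitely many points of $\PP^1$ are mapped outside $X^\circ$ by $\varphi_0$. Let $\tau_1,\ldots,\tau_s$ be those which are mapped to $D$. Join each $\tau_l$ to $\infty$ by a smooth arc $\gamma_l$ which avoids $0$, $1$ and all the other exceptional points. We take these arcs disjoint in $\CC$, straight near $\tau_l$, and radial near $\infty$.

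Choose $i=i(l)$ with $\varphi_0(\tau_l)\in G_i(T_i\times\{0\})$. Near $\tau_l$, the map $\varphi_0$ lifts through a local inverse of $G_i$. This lift continues along all of $\gamma_l$, including $\infty$, since $G_i$ is a covering over $X^\circ$. As $G_i$ is locally biholomorphic along the lifted compact arc, the lift extends to a neighbourhood of $\{0\}\times\gamma_l$. We obtain an open polydisc $B$, open neighbourhoods $O_l\subset\PP^1$ of $\gamma_l$, and holomorphic maps
$$(t_l,w_l):3B\times O_l\to T_i\times\CC,\qquad\varphi=G_i(t_l,w_l).$$
Choose small closed discs $C_l\subset O_l$ about $\tau_l$ such that the sets $C_l\cup\gamma_l$ are disjoint in $\CC$ and avoid the closure of a small neighbourhood $W$ of $\{0,1\}$. After shrinking $B$, we have $\varphi(m,\tau)\in Y$ whenever $m\in3B$ and $\tau\notin\bigcup_lC_l$. From now on $B$ and $W$ are fixed.

\emph{Removing the zeros of $w_l$.} Let $R$ be large. For each $l$, choose a crosscut $\kappa_l$ of $\oD_R$ which runs in along one side of $\gamma_l$, around $C_l$, and back along the other side. We arrange that the closed regions $Q_l$ cut off by these crosscuts are disjoint, avoid $\overline W$, and satisfy $C_l\subset\operatorname{int}Q_l$ and $Q_l\subset O_l$. Let $Q_0$ be the remaining region.

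Let $O_l'\subset(O_l\cap\CC)\setminus\bigcup_kC_k$ be a simply connected neighbourhood of the arc $\kappa_l$. The function $w_l$ has no zeros on $3B\times O_l'$, so it has a holomorphic logarithm there. This product is a Runge domain. Hence there are polynomials $\zeta_l^\nu(m,\tau)$ such that $\exp\zeta_l^\nu\to w_l$ locally uniformly on it. For $m\in2B$ and $b\in B$, define
$$\begin{aligned}
\Phi_0^\nu(m,\tau,b)&=\varphi(m+b,\tau)&&\text{for }\tau\in\CC\setminus\textstyle\bigcup_lC_l,\\
\Phi_l^\nu(m,\tau,b)&=G_i\bigl(t_l(m+b,\tau),\,\exp\zeta_l^\nu(m+b,\tau)\bigr)&&\text{for }\tau\in O_l\cap\CC.
\end{aligned}$$
All these maps take values in $Y$, because $G_i(T_i\times\CC^*)\subset Y$. For $\tau\in O_l'$, both converge to $\varphi(m+b,\tau)$, which is a spray since the curves in $M$ are free.

We apply Lemma~\ref{lem:gluing} with $L=\overline B\times\oD_{R-1}$ and $\lambda=\tau$. For large $\nu$, it gives a map
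$$\Psi_R\in\cO(\overline B\times\oD_{R-1},Y)$$
whose distance from $\varphi$ on $\overline B\times\overline W$ is less than $1/R$.

\emph{The link.} Let $\mu$ be a holomorphic local section of $m\mapsto(\varphi(m,0),\varphi(m,1))$ near $(y,y_1)$, with values in $B$. Choose coordinate charts at $y$ and $y_1$. For $y'$ in a small neighbourhood $V$ of $y$ and $b$ in a small polydisc in $\CC^n$, consider
$$\Psi_R\bigl(\mu(y'+b,\,y_1+b),\,\tau\bigr),\qquad\tau\in\Delta_{R-1}.$$
As $R\to\infty$, these maps converge for $\tau\in W$. Their limit equals $y'+b$ at $\tau=0$ and $y_1+b$ at $\tau=1$. Thus they give a link from the inclusion $V\to Y$ to the constant map $y_1$.
\end{proof}

\subsection{Proof of the main theorem and applications}

\begin{theorem}\label{thm:main}
Let $X$ be a rationally connected projective manifold and let $D\neq0$ be a simple normal crossing divisor such that $-(K_X+D)$ is nef. Assume that $D$ is irreducible, or that every component of $D$ is big. Then $X\setminus D$ is Oka.
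\end{theorem}

\begin{proof}
Corollary~\ref{cor:families} provides the morphisms $G_i$. By Proposition~\ref{prop:pushing}, the hypothesis of Theorem~\ref{thm:criterion} holds outside a proper Zariski closed subset of $X\setminus D$. Hence $X\setminus D$ is Oka.
\end{proof}

We first apply the theorem to Tian--Yau spaces.

\begin{corollary}\label{cor:tian-yau}
Let $X$ be a Fano manifold of dimension $n$ and let $D\in|-K_X|$ be smooth. Then $X\setminus D$ is Oka, and there is a surjective holomorphic map $\CC^n\to X\setminus D$.
\end{corollary}

\begin{proof}
Fano manifolds are rationally connected \cite[V.2.13]{Kol96}. If $n\geq2$, then $D$ is connected because it is ample, and so it is irreducible. If $n=1$, its components are big. Thus Theorem~\ref{thm:main} applies. Every connected Oka manifold of dimension $n$ is the image of a holomorphic map from $\CC^n$ by \cite{For17b}.
\end{proof}

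In Picard number one, we obtain a complete classification.

\begin{corollary}\label{cor:rank-one}
Let $X$ be a projective manifold of Picard number one and let $D\neq0$ be a simple normal crossing divisor. Then $X\setminus D$ is Oka if and only if $-(K_X+D)$ is nef. In particular, the complement of a simple normal crossing hypersurface of degree $d$ in $\PP^n$ is Oka if and only if $d\leq n+1$.
\end{corollary}

\begin{proof}
Every component of $D$ is ample. If $-(K_X+D)$ is nef, then $X$ is Fano and Theorem~\ref{thm:main} applies. Otherwise $K_X+D$ is ample, so every holomorphic map $\CC^n\to X\setminus D$, where $n=\dim X$, has identically vanishing Jacobian by \cite{CG72}. Then the inclusion of a coordinate ball cannot be approximated by entire maps, and $X\setminus D$ is not Oka.
\end{proof}

\begin{corollary}\label{cor:affine}
Let $V\subset\CC^{n+1}$, $n\geq2$, be a hypersurface of degree $d$ whose closure in $\PP^{n+1}$ is smooth and transversal to the hyperplane at infinity. Then $V$ is Oka if and only if $d\leq n+1$.
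\end{corollary}

\begin{proof}
Let $X$ be the closure of $V$ and $D$ its section at infinity, which is smooth and irreducible. By adjunction, $K_X+D\sim(d-n-1)D$. If $d\leq n+1$, then $X$ is Fano and Theorem~\ref{thm:main} applies. If $d\geq n+2$, then $V$ is not Oka by \cite{CG72}, as above.
\end{proof}

\end{document}
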